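\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks

\title{Sparse Equidistribution on Stochastic Time Changes\\ of Horocycle Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for almost every smooth time change of a compact horocycle flow, every orbit is equidistributed along the primes, along all polynomials and along any prescribed increasing integer sequence of polynomial growth. In particular, there are smooth mixing systems that satisfy a prime number theorem at every point.
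\end{abstract}

\section{Introduction}

The behavior of orbits at sparse sets of times is well understood for almost every point, thanks to the ergodic theorems of Bourgain \cite{Bo89} and Wierdl \cite{Wi88} along polynomials and primes. Statements about \emph{every} point are much harder, and unique ergodicity does not imply them \cite{Pa08}. A uniquely ergodic system satisfies a \emph{prime number theorem} when every orbit, sampled at the primes, is equidistributed. This is known, for example, for totally ergodic nilsystems \cite{GT12}, for uniquely ergodic analytic skew products on the two-torus \cite{KLR24} and for certain smooth weakly mixing flows \cite{Ka20}. Weakly mixing systems with all orbits equidistributed along the squares were found by Kasprzak \cite{Ks25}. None of these systems is mixing. For some mixing flows on the two-torus, Kanigowski \cite{Ka20} obtained a prime number theorem along a subsequence of scales. To our knowledge it has remained open whether any smooth mixing system satisfies a prime number theorem, or its analogue for the squares.

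The natural candidate is the horocycle flow of a closed hyperbolic surface. Conjectures of Margulis \cite{Mg00} and Shah \cite{Sh94} predict that all its orbits are equidistributed along primes, polynomials and powers $n^{\gamma}$. Venkatesh \cite{Ve10} proved this for $n^{\gamma}$ with $\gamma$ slightly larger than $1$, and Flaminio, Forni and Tanis \cite{FFT16} reached $\gamma<14/13$. For primes and products of two primes see \cite{SU15} and \cite{FKR24}. Smooth time changes of the horocycle flow are again uniquely ergodic and mixing \cite{Ma77}, so the same questions apply to them.

Our approach comes from rank-one transformations. Ornstein \cite{Or72} produced mixing by choosing spacers at random, and Creutz \cite{Cr21} let the spacers perform a random walk. The heart of \cite{Cr21} is a method for making one realization of the walk good for a continuum of parameters at once. One arranges that most terms of an average are governed by different random coordinates, deduces a tail bound smaller than any power of the length of the average, and takes a union over a finite net of parameters. We apply this method with the starting point of the orbit as the parameter. Inserting spacers delays an orbit, and the smooth way to delay an orbit is to change its speed.

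We therefore introduce stochastic time changes, in which the reciprocal of the speed is a random smooth function with independent Fourier coefficients. Our main result is the following.

\begin{theorem*}[Theorems \ref{T:main}, \ref{T:integers} and \ref{T:real}]
Let $M$ be the unit tangent bundle of a closed hyperbolic surface, and let $(a_n)$ be a strictly increasing sequence of integers of polynomial growth. Almost every stochastic time change $(T^t)$ of the horocycle flow on $M$ is mixing for its invariant smooth probability $\mu$ and satisfies
\[
\sup_{x\in M}\Big|\frac1N\sum_{n=1}^{N}f(T^{a_n}x)-\int f\,d\mu\Big|=O\big((\log N)^{-A}\big)
\]
for all $f\in C^\infty(M)$ and all $A>0$. Almost surely the same estimate holds for all the sequences $q(n)$ and $q(p_n)$ simultaneously, where $p_n$ is the $n^{th}$ prime and $q$ is any nonconstant real polynomial or any power $cs^{\gamma}$ with $c\neq0$ and $\gamma>0$.
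\end{theorem*}

This settles the existence problem above. It also shows that the analogues of the Margulis and Shah conjectures hold for a $C^\infty$-dense set of time changes. It does not prove those conjectures for the horocycle flow itself.

The main new ingredient is an interpolation theorem (Theorem \ref{T:interp}). In a rank-one construction the increments of the spacers are independent by definition. Here one smooth function determines the delays of all orbits at all times, and a long orbit returns again and again to every small ball. We show that nevertheless the delays at well separated times along any orbit can be prescribed independently, using a function of low frequency whose size is about the inverse square root of the length of the orbit. We construct the function on a short arc and transport it to the long arc by the wave equation of the Casimir operator.

The identity behind this transport is a form of the differential equation used by Ratner \cite{Ra87}, Burger \cite{Bu90} and Ravotti \cite{Rv23}. That horocycle integrals have square-root fluctuations with infinitely many modes is known from Flaminio and Forni \cite{FF03} and Bufetov and Forni \cite{BF14}. What we need is a lower bound valid at every point and for many arcs at once. Our use of rescaled Sobolev norms follows the idea of \cite{FFT16}. The passage from interpolation to a tail bound combines a shift of the random coefficients, in the manner of Cameron and Martin, with Bernstein's exponential moment method.

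\section{Preliminaries}

\subsection{Sampling Families}

\begin{definition}
Let $C\geq1$. An $N$-tuple $a=(a_1,\dots,a_N)$ of real numbers is \textbf{$C$-admissible} when its terms lie in an interval of length $N^{C}$ and no interval $[t,t+1)$ contains more than $N^{1-1/C}$ of them, counted with multiplicity.

A \textbf{polynomial family} is a sequence $\cA=(\cA_N)$, where $\cA_N$ is a possibly empty set of $N$-tuples, for which there is a $C$ such that for all large $N$ we have $\#\cA_N\leq N^C$ and every member of $\cA_N$ is $C$-admissible.
\end{definition}

Both conditions become weaker as $C$ increases. A single sequence $(a_n)$ is identified with the family $\cA_N=\{(a_1,\dots,a_N)\}$.

\begin{definition}
Real numbers $t_0<t_1<\dots<t_J$ are \textbf{$(S,B)$-spread} when $t_J-t_0\leq S$ and $t_j-t_{j-1}\geq S/B$ for all $j$. Note that this forces $J\leq B$.
\end{definition}

\subsection{Equidistribution Along a Family}

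\begin{definition}
Let $(T^t)$ be a smooth flow on a compact manifold $M$ preserving a probability $\mu$. The flow is \textbf{strongly equidistributed} along $\cA$ when for every $f\in C^\infty(M)$ and every $A>0$,
\[
\max_{a\in\cA_N}\ \sup_{x\in M}\Big|\frac1N\sum_{n=1}^N f(T^{a_n}x)-\mu(f)\Big|=O\big((\log N)^{-A}\big).
\]
\end{definition}

By approximation, the left side then tends to zero for every continuous $f$.

\section{Horocycle Flows}

Fix a torsion-free cocompact lattice $\Gamma<\mathrm{PSL}_2(\R)$. Let $M=\Gamma\backslash\mathrm{PSL}_2(\R)$, and let $m$ be the Haar probability on $M$. The matrices
\[
U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
X=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad
V=\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
define vector fields on $M$ with $[X,U]=U$, $[X,V]=-V$ and $[U,V]=2X$. Their flows are the \textbf{horocycle flow} $h_sx=x\exp(sU)$, the \textbf{geodesic flow} $g_tx=x\exp(tX)$ and the opposite horocycle flow $\bar h_bx=x\exp(bV)$. We write $\|f\|_{C^k}$ for the largest supremum norm of $Wf$ over words $W$ of length at most $k$ in $U,X,V$. The notation $\lesssim$ hides constants that depend only on $\Gamma$ and on the data $\rho_0,(\sigma_k)$ fixed in Section \ref{S:stoch}.

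Put $Y=(U+V)/2$ and $\Theta=(U-V)/2$, and give $M$ the metric $d$ in which $X,Y,\Theta$ are orthonormal. Since $\mathrm{Ad}(\exp sU)$ is quadratic in $s$,
\begin{equation}\label{E:basic}
d(h_sx,h_sy)\lesssim(1+s^2)\,d(x,y).\qquad\text{Also}\qquad g_{-t}h_s=h_{se^t}\,g_{-t}.
\end{equation}
Fix $\epsilon_0\in(0,1)$ such that $(s,r,b)\mapsto\bar h_bg_rh_sy$ embeds $[-\epsilon_0,\epsilon_0]^3$ in $M$ for every $y\in M$. Multiplying matrices shows that in these coordinates
\begin{equation}\label{E:coords}
V=\partial_b,\qquad X=\partial_r+b\,\partial_b,\qquad U=e^r\partial_s-2b\,\partial_r-b^2\partial_b,
\end{equation}
and $m$ is a constant multiple of $e^{-r}ds\,dr\,db$.

The \textbf{Casimir operator} and the \textbf{Laplacian} are
\begin{equation}\label{E:casimir}
\square=-(X^2-X+UV)-\tfrac14,\qquad \Delta=-(X^2+Y^2+\Theta^2)=\square+\tfrac14-2\Theta^2 .
\end{equation}
We use the following standard facts (see for instance \cite{FF03}). The operator $\square$ commutes with $U,X,V$, and so does every bounded function of $\square$. The space $L^2(m)$ has an orthonormal basis of smooth joint eigenfunctions of $\square$ and $\Theta$. We say that $F$ has \textbf{type} $(\omega,n)$ when $\square F=\omega F$ and $\Theta F=inF$; here $\omega\in\R$ and $n\in\Z$. In that case $\Delta F=(\omega+\frac14+2n^2)F$. Since $[\Theta,X\pm iY]=\pm i(X\pm iY)$, the function $XF$ is a sum of functions of types $(\omega,n+1)$ and $(\omega,n-1)$.

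Let $\varphi_1,\varphi_2,\dots$ be a real orthonormal basis of eigenfunctions of $\Delta$, listed by increasing eigenvalue. By Weyl's law, at most $O(\Lambda^3)$ eigenvalues lie below $\Lambda^2$ for $\Lambda\geq1$. Each norm $\|\varphi_k\|_{C^r}$ grows at most polynomially in $k$, and the coefficients of a smooth function decay faster than every power of $k$.

\begin{theorem}[Burger \cite{Bu90}; see also \cite{FF03}]\label{T:burger}
There is an $\alpha\in(0,1)$ such that for all $f\in C^4(M)$, $x\in M$ and $L>0$,
\[
\Big|\int_0^Lf(h_sx)\,ds-L\,m(f)\Big|\lesssim L^{1-\alpha}\|f\|_{C^4}.
\]
\end{theorem}

For a positive $\rho\in C^\infty(M)$, the \textbf{time change} with density $\rho$ is the flow of $U/\rho$. Explicitly,
\begin{equation}\label{E:tau}
T^tx=h_{\tau(x,t)}x,\qquad\text{where}\qquad\int_0^{\tau(x,t)}\rho(h_sx)\,ds=t .
\end{equation}
It preserves the probability $\mu=\rho\,m/m(\rho)$.

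\begin{theorem}[Marcus \cite{Ma77}; see also \cite{FU12}]\label{T:marcus}
Every time change with a smooth positive density is mixing with respect to $\mu$.
\end{theorem}

\section{Stochastic Time Changes}\label{S:stoch}

\begin{definition}
Let $\rho_0\in C^\infty(M)$ be positive. A \textbf{scale sequence} for $\rho_0$ is a sequence of positive numbers $\sigma_k$ such that
\begin{enumerate}
\item[(i)] $\sigma_k=O(k^{-r})$ for every $r$;
\item[(ii)] for every $\epsilon>0$, $\sigma_k\geq\exp(-k^{\epsilon})$ for all large $k$; and
\item[(iii)] $\sum_k\sigma_k\|\varphi_k\|_\infty\leq\frac14\min\rho_0$.
\end{enumerate}
\end{definition}

An example is $\sigma_k=c\exp(-(\log k)^2)$ with $c>0$ small. We fix $\rho_0$ and $(\sigma_k)$ from now on.

\begin{definition}
For $\xi\in[-2,2]^{\N}$ set
\[
\rho_\xi=\rho_0+\sum_k\sigma_k\xi_k\varphi_k ,
\]
and let $T_\xi^t$, $\tau_\xi$ and $\mu_\xi$ be the corresponding objects from \eqref{E:tau}. Let $P$ be the product of the uniform probabilities on $\Xi=[-1,1]^{\N}$. When $\xi$ has law $P$, we call $(T^t_\xi)$ a \textbf{stochastic time change} of the horocycle flow.
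\end{definition}

The integral $\int_0^s(\rho_\xi-\rho_0)(h_ux)\,du$ is the \textbf{delay} accumulated by the orbit of $x$. It plays the role of the random walk of spacers in \cite{Cr21}. The larger cube $[-2,2]^{\N}$ only gives us room to shift $\xi$. On that cube the functions $\rho_\xi$ are smooth and bounded in every $C^r$, and there is a $\kappa\geq1$ with $\kappa^{-1}\leq\rho_\xi\leq\kappa$.

\begin{proposition}\label{P:uniform}
For all $\xi\in[-2,2]^{\N}$, $x,y\in M$, $t\in\R$, $L>0$ and $f\in C^4(M)$,
\begin{align*}
(i)\quad&\kappa^{-1}\leq\partial_t\tau_\xi(x,t)\leq\kappa;\\
(ii)\quad&d(T_\xi^tx,T_\xi^ty)\lesssim(1+|t|)^3d(x,y);\text{ and}\\
(iii)\quad&\Big|\frac1L\int_0^Lf(T^t_\xi x)\,dt-\mu_\xi(f)\Big|\lesssim L^{-\alpha}\|f\|_{C^4}.
\end{align*}
\end{proposition}

\begin{proof}
Differentiating \eqref{E:tau} gives (i). By \eqref{E:basic}, the integrals of $\rho_\xi$ along the horocycles of $x$ and $y$ up to time $\tau_\xi(x,t)$ differ by $O((1+|t|)^3d(x,y))$. The same bound therefore holds for $|\tau_\xi(x,t)-\tau_\xi(y,t)|$, and (ii) follows from \eqref{E:basic}. For (iii), the function $F=(f-\mu_\xi(f))\rho_\xi$ has $m(F)=0$, and
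\[
\int_0^L\big(f(T_\xi^tx)-\mu_\xi(f)\big)\,dt=\int_0^{\tau_\xi(x,L)}F(h_sx)\,ds .
\]
Now apply Theorem \ref{T:burger}.
\end{proof}

\section{Properties of Stochastic Time Changes}

\subsection{Basic Technical Properties}

The first lemma reduces admissible tuples to spread ones.

\begin{lemma}\label{L:group}
Let $C,J\geq1$ be integers, let $B=(2J+2)^{4C^2}$, and let $a$ be a $C$-admissible $N$-tuple. There are disjoint subsets of $\{1,\dots,N\}$, each of size $J+1$, which cover all but at most $4(J+1)N^{1-1/(4C)}$ indices, and such that the terms indexed by each subset are $(S,B)$-spread for some $S\geq N^{1/(2C)}$.
\end{lemma}

\begin{proof}
Put $S_i=N^{1/(2C)}B^i$, and let $I\geq1$ be least with $S_I>N^C$. Place all the terms in a half-open interval of length $S_I$. Divide it into $B$ equal children, and continue down to length $S_0$.

Let $E$ be the set of indices not yet used, and call an interval occupied if it contains some $a_n$ with $n\in E$. Suppose that an interval of length $S_i$, $i\geq1$, has at least $2J+2$ occupied children. Choose $J+1$ of them, no two adjacent, and one index of $E$ from each. The corresponding terms are $(S_i,B)$-spread. Remove these indices from $E$ and repeat.

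When the process stops, the number of occupied intervals of length $S_0$ is at most
\[
(2J+2)^I\leq(2J+2)N^{1/(4C)},
\]
because $B^{I-1}\leq N^C$. Each of them contains at most $2S_0N^{1-1/C}=2N^{1-1/(2C)}$ terms.
\end{proof}

For $\Lambda\geq1$ introduce the rescaled fields
\[
\tilde U=\Lambda^{-1/2}U,\qquad\tilde X=\Lambda^{-1}X,\qquad\tilde V=\Lambda^{-1/2}V .
\]
Let $\|F\|_{k,\Lambda}=\sum_W\|WF\|_2$, the sum running over words of length at most $k$ in these fields. A function of $\square$ bounded by one does not increase these norms. By elliptic regularity, the norm $\|F\|_{H^3}=\|(1+\Delta)^{3/2}F\|_2$ satisfies
\begin{equation}\label{E:compare}
\|F\|_{3,\Lambda}\lesssim\|F\|_{H^3}\lesssim\Lambda^3\|F\|_{3,\Lambda}.
\end{equation}

\begin{lemma}\label{L:sobolev}
For $\Lambda\geq\epsilon_0^{-2}$ and smooth $F$ we have $\|F\|_\infty\lesssim\Lambda\|F\|_{2,\Lambda}$.
\end{lemma}

\begin{proof}
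In the coordinates \eqref{E:coords} centered at any $y$, put
$(s,r,b)=(\Lambda^{-1/2}t_1,\Lambda^{-1}t_2,\Lambda^{-1/2}t_3)$ with $t\in[-1,1]^3$. Then
\[
\partial_{t_3}=\tilde V,\qquad
\partial_{t_2}=\tilde X-\Lambda^{-1}t_3\tilde V,\qquad
\partial_{t_1}=e^{-t_2/\Lambda}\big(\tilde U+2t_3\tilde X-\Lambda^{-1}t_3^2\tilde V\big).
\]
The coefficients and their derivatives are bounded uniformly in $\Lambda$, and $dt$ is comparable to $\Lambda^2dm$. The Sobolev inequality on the cube $[-1,1]^3$, with two derivatives, gives $|F(y)|\lesssim\Lambda\|F\|_{2,\Lambda}$.
\end{proof}

\subsection{The Wave Equation}

The next lemma gives a quantity that is conserved, up to boundary terms, while a horocycle arc is expanded by the geodesic flow.

\begin{lemma}\label{L:wave}
Let $\psi$ be a finite sum of functions of types $(\omega,n)$ with $\omega>0$. Set
\[
\psi_t=\cos(t\sqrt\square)\,\psi,\qquad \eta_t=(\tfrac12-X)\psi_t-\partial_t\psi_t .
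\]
Then for every $y\in M$, every bounded interval $I$ and every $R\geq0$,
\[
\Big|e^{R/2}\int_I\eta_R(g_{-R}h_sy)\,ds-\int_I\big((\tfrac12-X)\psi\big)(h_sy)\,ds\Big|\leq4\sup_t\|V\psi_t\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $Z(t)=e^{t/2}\int_I\eta_t(g_{-t}h_sy)\,ds$. Since $\partial_t^2\psi_t=-\square\psi_t$, equation \eqref{E:casimir} gives
\[
(\tfrac12-X+\partial_t)\eta_t=\big((\tfrac12-X)^2+\square\big)\psi_t=-UV\psi_t .
\]
By \eqref{E:basic}, $\frac{d}{ds}F(g_{-t}h_sy)=e^t(UF)(g_{-t}h_sy)$ for every smooth $F$. Hence, if $I$ has endpoints $s_-<s_+$,
\[
Z'(t)=-e^{t/2}\int_I(UV\psi_t)(g_{-t}h_sy)\,ds=-e^{-t/2}\Big[(V\psi_t)(g_{-t}h_sy)\Big]_{s=s_-}^{s=s_+}.
\]
Integrate over $[0,R]$, and note that $\eta_0=(\frac12-X)\psi$.
\end{proof}

We now construct initial data for which the boundary terms are negligible. The data oscillate in the geodesic direction, and this places them almost entirely in the positive spectrum of $\square$.

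\begin{lemma}\label{L:packet}
Let $B$ be sufficiently large and $\Lambda=B^{104}$. Let $y\in M$, and let $I\subset[0,\epsilon_0]$ be an interval of length at least $\epsilon_0/B$. There are a smooth function $\chi$, supported in the interior of $I$ and with $\int\chi=1$, and a real function $\psi$ on $M$ such that
\begin{align*}
(i)\quad&\psi\text{ is a finite sum of functions of types $(\omega,n)$ with }\Lambda^2/4\leq\omega\leq4\Lambda^2\text{ and }|n|\leq\Lambda;\\
(ii)\quad&\|\psi\|_{3,\Lambda}\lesssim B^{11}\Lambda^{-13/8};\text{ and}\\
(iii)\quad&\big|\big((\tfrac12-X)\psi\big)(h_sy)-\chi(s)\big|\lesssim B^{-2}\text{ for all }s\in[0,\epsilon_0].
\end{align*}
\end{lemma}

\begin{proof}
Take for $\chi$ a rescaled bump function, so that its $k^{th}$ derivative is $O_k(B^{k+1})$. Fix a real $\beta\in C_c^\infty(-1,1)$ with $\beta(0)=1$. In the coordinates \eqref{E:coords} centered at $y$ define
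\[
\psi^{\circ}=-\Lambda^{-1}\sin(\Lambda r)\,\chi(s)\,\beta(\Lambda^{3/4}r)\,\beta(\Lambda^{1/2}b),
\]
and extend by zero. On the arc $r=b=0$ we have $\psi^\circ=0$ and $X\psi^\circ=-\chi$. Therefore
\begin{equation}\label{E:onarc}
\big((\tfrac12-X)\psi^\circ\big)(h_sy)=\chi(s)\qquad(0\leq s\leq\epsilon_0).
\end{equation}

Put $v=\Lambda^{3/4}r$ and $z=\Lambda^{1/2}b$. Then $\psi^\circ$ is a combination, with coefficients of modulus $1/(2\Lambda)$, of the two functions $e^{\pm i\Lambda r}G(s,v,z)$, where $G=\chi(s)\beta(v)\beta(z)$. By \eqref{E:coords}, the vector fields act on the amplitude of any function of this form by
\begin{align*}
\tilde V&:\quad\partial_z,\\
X\mp i\Lambda&:\quad\Lambda^{3/4}\partial_v+z\,\partial_z,\\
\tilde U&:\quad\mp2iz+\Lambda^{-1/2}e^{r}\partial_s-2\Lambda^{-1/4}z\,\partial_v-\Lambda^{-1}z^2\partial_z .
\end{align*}
Thus $\tilde U$, $\tilde X$, $\tilde V$ and $\Lambda^{-3/4}(X\mp i\Lambda)$ act by first order operators in $(s,v,z)$ whose coefficients, with all their derivatives, are bounded on the support uniformly in $\Lambda$. The same is true of $\Lambda^{-1/2}\Theta$. Since
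\[
\square-\Lambda^2=-(X-i\Lambda)(X+i\Lambda)+X-UV-\tfrac14,
\]
the operator $\Lambda^{-7/4}(\square-\Lambda^2)$ acts by a second order operator with coefficients bounded in the same sense. The support of $\psi^\circ$ has measure $O(\Lambda^{-5/4})$, and we shall differentiate $G$ at most ten times. Writing $Q=B^{11}\Lambda^{-13/8}$, we obtain
\begin{equation}\label{E:symbol}
\|\psi^\circ\|_{3,\Lambda}\lesssim Q,\qquad
\|(\square-\Lambda^2)^2\psi^\circ\|_{3,\Lambda}\lesssim\Lambda^{7/2}Q,\qquad
\|\Theta^7\psi^\circ\|_{3,\Lambda}\lesssim\Lambda^{7/2}Q .
\end{equation}

Let $\Pi_1$ be the spectral projection to $\Lambda^2/4\leq\omega\leq4\Lambda^2$, and let $\Pi_2$ be the projection to $|n|\leq\Lambda$. Set $\psi=\Pi_1\Pi_2\psi^\circ$. This function is real. It satisfies (i), the sum being finite because $\Delta$ is bounded on the range of $\Pi_1\Pi_2$.

Off the range of $\Pi_1$ we have $|\omega-\Lambda^2|\geq\frac34\Lambda^2$, so
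\[
\|(1-\Pi_1)\psi^\circ\|_{3,\Lambda}\lesssim\Lambda^{-4}\|(\square-\Lambda^2)^2\psi^\circ\|_{3,\Lambda}\lesssim\Lambda^{-1/2}Q .
\]
Since $\Theta$ commutes with $\Delta$, \eqref{E:compare} and \eqref{E:symbol} give
\[
\|(1-\Pi_2)\psi^\circ\|_{3,\Lambda}\lesssim\Lambda^{-7}\|\Theta^7\psi^\circ\|_{H^3}\lesssim\Lambda^{-7+3+7/2}Q=\Lambda^{-1/2}Q .
\]
As $\psi^\circ-\psi=(1-\Pi_1)\psi^\circ+\Pi_1(1-\Pi_2)\psi^\circ$, it follows that $\|\psi^\circ-\psi\|_{3,\Lambda}\lesssim\Lambda^{-1/2}Q$. This proves (ii). By Lemma \ref{L:sobolev},
\[
\|(\tfrac12-X)(\psi^\circ-\psi)\|_\infty\lesssim\Lambda^2\|\psi^\circ-\psi\|_{3,\Lambda}\lesssim\Lambda^{3/2}Q=B^{11}\Lambda^{-1/8}=B^{-2}.
\]
Together with \eqref{E:onarc} this proves (iii).
\end{proof}

\subsection{Interpolation of Delays}

\begin{theorem}\label{T:interp}
There is a $B_0$, depending only on $\Gamma$, with the following property. Let $B\geq B_0$, $S\geq1$ and $x\in M$, and let $0=s_0<s_1<\dots<s_J$ be $(S,B)$-spread. Then for every $w\in\R^J$ there is a function $\eta$ in the real span of $\{\varphi_k:k\leq B^{313}\}$ such that
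\[
\int_0^{s_j}\eta(h_sx)\,ds=w_j\quad(1\leq j\leq J)
\qquad\text{and}\qquad
\|\eta\|_2\leq B^2S^{-1/2}\|w\|_\infty .
\]
\end{theorem}

Note that the range of frequencies does not depend on $S$.

\begin{proof}
Let $e^R=S/\epsilon_0$, $y=g_Rx$ and $I_j=[e^{-R}s_{j-1},e^{-R}s_j]$. These intervals lie in $[0,\epsilon_0]$, have disjoint interiors and have length at least $\epsilon_0/B$. Let $\chi^{(i)}$ and $\psi^{(i)}$ be given by Lemma \ref{L:packet} for $I_i$. Let $\eta^{(i)}$ be the function $\eta_R$ that Lemma \ref{L:wave} associates with $\psi^{(i)}$.

By \eqref{E:basic}, $g_{-R}h_sy=h_{se^R}x$. Hence
\[
E_{ji}:=e^{-R/2}\int_{s_{j-1}}^{s_j}\eta^{(i)}(h_sx)\,ds=e^{R/2}\int_{I_j}\eta^{(i)}(g_{-R}h_sy)\,ds .
\]
On the spectral range in question, $\cos(t\sqrt\square)$ is a function of $\square$ bounded by one. Lemmas \ref{L:sobolev} and \ref{L:packet}(ii) therefore give, for all $t$,
\[
\|V\psi^{(i)}_t\|_\infty\lesssim\Lambda^{3/2}\|\psi^{(i)}\|_{3,\Lambda}\lesssim B^{11}\Lambda^{-1/8}=B^{-2}.
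\]
By Lemmas \ref{L:wave} and \ref{L:packet}(iii),
\[
E_{ji}=\int_{I_j}\chi^{(i)}+O(B^{-2})=\delta_{ij}+O(B^{-2}).
\]
Since $J\leq B$, for large $B$ the matrix $E$ is invertible, and its inverse has norm at most $2$ on $\ell^\infty$.

Put $w_0=0$, let $c=E^{-1}(w_j-w_{j-1})_{j=1}^J$, and set
\[
\eta=e^{-R/2}\sum_{i=1}^Jc_i\,\eta^{(i)} .
\]
This function has the required integrals, and $\|c\|_\infty\leq4\|w\|_\infty$. Also
\[
\|\eta^{(i)}\|_2\lesssim\Lambda\|\psi^{(i)}\|_{1,\Lambda}\lesssim B^{11}\Lambda^{-5/8}\leq1,
\]
so $\|\eta\|_2\lesssim BS^{-1/2}\|w\|_\infty$. Finally, $\eta$ is a sum of functions of types $(\omega,n)$ with $\omega\leq4\Lambda^2$ and $|n|\leq\Lambda+1$. These have Laplace eigenvalue at most $7\Lambda^2$, so only $\varphi_k$ with $k\lesssim\Lambda^3=B^{312}$ occur. Taking $B_0$ large absorbs the constants.
\end{proof}

\subsection{Large Deviations at Spread Times}

We can now show that the positions of an orbit at spread times obey the same kind of tail bound as independent samples from the invariant measure.

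\begin{theorem}\label{T:ld}
For all $D\geq1$ and $\theta>0$ there is an $N_0$ such that the following holds for $N\geq N_0$. Suppose that
\[
(\log N)^{-D}\leq\delta\leq1,\qquad B\leq(\log N)^D,\qquad S\geq N^\theta,
\]
and that $0=t_0<t_1<\dots<t_J$ are $(S,B)$-spread. Then for every $x\in M$ and every real $f$ with $\|f\|_{C^4}\leq1$,
\[
P\Big(\Big|\sum_{j=1}^J\big(f(T_\xi^{t_j}x)-\mu_\xi(f)\big)\Big|\geq\delta J\Big)\leq4\exp(-\delta^2J/32).
\]
\end{theorem}

\begin{proof}
Put $\lambda=\delta/8$ and $\epsilon=\delta/16$, and write
\[
Y(\xi,t)=f(T^t_\xi x)-\mu_\xi(f),\qquad \tau_j(\xi)=\tau_\xi(x,t_j),\qquad
F(\xi)=\exp\Big(\lambda\sum_{j=1}^JY(\xi,t_j)\Big).
\]
We shall bound $\int F\,dP$. By Proposition \ref{P:uniform}(iii) there is an $L$ with $1\leq L\lesssim\delta^{-1/\alpha}$ such that
\begin{equation}\label{E:mean}
\Big|\frac1L\int_0^LY(\xi,t-u)\,du\Big|\leq\epsilon\qquad\text{for all }t\in\R\text{ and }\xi\in[-2,2]^{\N}.
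\end{equation}
Define integers
\[
\ell_1=\lceil\kappa(L+1)\rceil,\quad \ell=\lceil64\delta^{-2}\ell_1\rceil,\quad \ell'=\ell+\ell_1,\quad
B'=\lceil\max(4\kappa^2B,B_0)\rceil,\quad K=(B')^{313},
\]
and let $\gamma=N^{-\theta/3}$. All of $J,L,\ell,B',K$ are bounded by a fixed power of $\log N$. Below, $N$ is large in terms of $D$ and $\theta$ only.

For $s\in\Z^J$ and a positive integer $l$, define the cell
\[
\cC(s,l)=\{\xi\in[-2,2]^{\N}:\ -l\leq\tau_j(\xi)-s_j<l\text{ for }1\leq j\leq J\}.
\]
Every $\xi$ lies in exactly $(2l)^J$ of the cells $\cC(s,l)$. In particular,
\begin{equation}\label{E:cells}
\int F\,dP=(2\ell)^{-J}\sum_{s}\int_{\Xi\cap\cC(s,\ell)}F\,dP .
\end{equation}

Fix $s$ such that $\Xi\cap\cC(s,\ell)$ is nonempty, and fix $w\in[0,L]^J$. By Proposition \ref{P:uniform}(i), the numbers $0=s_0,s_1,\dots,s_J$ have gaps at least $S/(\kappa B)-2\ell\geq S/(2\kappa B)$, and $s_J\leq2\kappa S$. So they are $(2\kappa S,B')$-spread. Theorem \ref{T:interp} provides
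\[
\eta=\sum_{k\leq K}\sigma_k\zeta_k\varphi_k\qquad\text{with}\qquad\int_0^{s_j}\eta(h_ux)\,du=w_j
\qquad\text{and}\qquad\|\eta\|_2\leq N^{-\theta/2+o(1)} .
\]
By property (ii) of a scale sequence, $1/\sigma_k\leq\exp(\sqrt{\log N})$ for all $k\leq K$. Hence $\max_k|\zeta_k|\leq\gamma$ and $\|\eta\|_\infty\leq\gamma$. Put $\zeta_k=0$ for $k>K$.

Let $\Xi^+$ be the cube obtained from $\Xi$ by replacing its first $K$ factors with $[-1-\gamma,1+\gamma]$. Let $P^+$ be the product measure on $\Xi^+$ that is one half of Lebesgue measure in each factor. Its total mass is $(1+\gamma)^K\leq2$.

Take $\xi\in\Xi\cap\cC(s,\ell)$ and set $\xi'=\xi-\zeta\in\Xi^+$. Then $\rho_{\xi'}=\rho_\xi-\eta$. Since $|\tau_j(\xi)-s_j|\leq\ell$,
\[
\int_0^{\tau_j(\xi)}\rho_{\xi'}(h_ux)\,du=t_j-w_j+e_j\qquad\text{with}\qquad|e_j|\leq\ell\gamma\leq1 .
\]
By \eqref{E:tau} this says that
\[
\tau_j(\xi)=\tau_{\xi'}(x,t_j-w_j+e_j)\qquad\text{and}\qquad T_\xi^{t_j}x=T_{\xi'}^{t_j-w_j+e_j}x .
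\]
The first identity gives $|\tau_j(\xi')-\tau_j(\xi)|\leq\kappa(L+1)\leq\ell_1$, so that $\xi'\in\cC(s,\ell')$. The second, together with $|\mu_\xi(f)-\mu_{\xi'}(f)|\lesssim\gamma$, gives
\[
|Y(\xi,t_j)-Y(\xi',t_j-w_j)|\leq\epsilon .
\]
The map $\xi\mapsto\xi-\zeta$ is a translation in the first $K$ coordinates. Therefore
\[
\int_{\Xi\cap\cC(s,\ell)}F\,dP\leq e^{\lambda\epsilon J}\int_{\Xi^+\cap\cC(s,\ell')}\ \prod_{j=1}^Je^{\lambda Y(\xi',t_j-w_j)}\,dP^+(\xi').
\]

This inequality holds for every $w\in[0,L]^J$, and its left side does not involve $w$. We average it over $w$, and the average of the product is the product of the averages. We have $|Y|\leq2$, and $e^z\leq1+z+z^2$ for $|z|\leq1$. So by \eqref{E:mean} each of the $J$ averages is at most $1+\lambda\epsilon+4\lambda^2$. Thus
\[
\int_{\Xi\cap\cC(s,\ell)}F\,dP\leq e^{(2\lambda\epsilon+4\lambda^2)J}\,P^+\big(\Xi^+\cap\cC(s,\ell')\big).
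\]
Summing over $s$ in \eqref{E:cells}, and using $\log(\ell'/\ell)\leq\delta^2/64$, we get
\[
\int F\,dP\leq2\,(\ell'/\ell)^Je^{(2\lambda\epsilon+4\lambda^2)J}\leq2\exp(3\delta^2J/32).
\]
Since $\lambda\delta=4\delta^2/32$, Markov's inequality gives
\[
P\Big(\sum_{j=1}^JY(\xi,t_j)\geq\delta J\Big)\leq2\exp(-\delta^2J/32).
\]
The same bound for $-f$ completes the proof.
\end{proof}

\section{Equidistribution on Stochastic Time Changes}

\begin{theorem}\label{T:main}
Let $\cA$ be a polynomial family. Then almost every stochastic time change of the horocycle flow is mixing and strongly equidistributed along $\cA$.
\end{theorem}

\begin{proof}
Mixing holds for every $\xi$ by Theorem \ref{T:marcus}. Let $C$ be an integer as in the definition of a polynomial family. It suffices to treat each positive integer $A$ separately. Set
\[
\delta=(\log N)^{-A},\qquad J=\lceil(\log N)^{2A+2}\rceil,\qquad B=(2J+2)^{4C^2},\qquad f_k=\varphi_k/\|\varphi_k\|_{C^4}.
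\]
For each $a\in\cA_N$ fix groups of indices as in Lemma \ref{L:group}. Fix also an $N^{-3C-1}$-dense set $M_N\subset M$ with $O(N^{9C+3})$ points. None of these choices depends on $\xi$.

Consider a tuple $a\in\cA_N$, one of its groups with terms $t_0<\dots<t_J$, an index $k\leq N$ and a point $y\in M_N$. By Theorem \ref{T:ld} with $\theta=1/(2C)$, for large $N$ the inequality
\begin{equation}\label{E:good}
\Big|\sum_{j=1}^J\big(f_k(T_\xi^{t_j-t_0}y)-\mu_\xi(f_k)\big)\Big|<\delta J
\end{equation}
fails with probability at most $4\exp(-(\log N)^2/32)$. There are $O(N^{10C+5})$ choices of tuple, group, index and point. By the Borel--Cantelli lemma, almost surely \eqref{E:good} holds for all of them once $N$ is large. Fix such a $\xi$ and such an $N$.

Let $x\in M$ be arbitrary. For a given group, choose $y\in M_N$ within $N^{-3C-1}$ of $T_\xi^{t_0}x$. Since $t_J-t_0\leq N^C$, Proposition \ref{P:uniform}(ii) gives
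\[
d(T_\xi^{t_j}x,T_\xi^{t_j-t_0}y)\lesssim1/N\qquad\text{for all }j .
\]
Hence the average of $f_k(T^t_\xi x)-\mu_\xi(f_k)$ over the $J+1$ times in the group has modulus at most $\delta+2/J+O(1/N)$. The indices outside the groups form a proportion $O(JN^{-1/(4C)})$ of all indices. Therefore, for large $N$,
\[
\max_{k\leq N}\ \max_{a\in\cA_N}\ \sup_{x\in M}\Big|\frac1N\sum_{n=1}^Nf_k(T_\xi^{a_n}x)-\mu_\xi(f_k)\Big|\leq2\delta .
\]

Finally, write $f\in C^\infty(M)$ as $\sum_kc_kf_k$, where $c_k$ decays faster than every power of $k$. The corresponding error for $f$ is at most
\[
2\delta\sum_{k\leq N}|c_k|+2\sum_{k>N}|c_k|=O\big((\log N)^{-A}\big).\qedhere
\]
\end{proof}

\begin{remark}\label{R:dense}
The theorem applies to countably many families at once. The density $\rho_0$ is arbitrary, and multiplying $(\sigma_k)$ by a small constant confines all the $\rho_\xi$ to any given $C^\infty$ neighborhood of $\rho_0$. So the good time changes are dense among all smooth time changes. In particular they accumulate on the horocycle flow.
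\end{remark}

\section{Examples of Equidistributed Sequences}

\subsection{The Primes and Other Integer Sequences}

\begin{theorem}\label{T:integers}
Fix countably many strictly increasing integer sequences $(a_n)$, each with $a_n=O(n^C)$ for some $C$. Then almost every stochastic time change is strongly equidistributed along all of them. In particular, there is a mixing $C^\infty$ diffeomorphism $T$ of a closed three-manifold, preserving a smooth probability $\mu$, such that for all smooth $f$ and all $A>0$,
\[
\frac1{\pi(N)}\sum_{p\leq N}f(T^px)=\int f\,d\mu+O\big((\log N)^{-A}\big)
\]
uniformly in $x$, the sum running over the primes.
\end{theorem}

\begin{proof}
Each such sequence is a polynomial family, so Theorem \ref{T:main} applies. The primes have polynomial growth by Chebyshev's estimate. Take for $T$ the time-one map.
\end{proof}

No arithmetic property of the sequence is used. The theorem applies equally to the squares, to $\lfloor n^{\gamma}\rfloor$ for a given $\gamma\geq1$, and to the products of two primes. The exceptional set of time changes must depend on the sequence. Indeed, for a fixed time change the integer times at which one orbit visits a small ball have positive density, and that orbit is not equidistributed along them.

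\subsection{Real Polynomials and Powers}

Since Theorem \ref{T:main} allows polynomially many tuples of each length, it also covers families with real parameters.

\begin{theorem}\label{T:real}
Almost every stochastic time change is strongly equidistributed along $(q(n))$ and along $(q(p_n))$, simultaneously for all functions
\[
q(s)=c_1s^{\gamma_1}+\dots+c_rs^{\gamma_r}
\]
with real coefficients, real exponents $\gamma_1>\dots>\gamma_r\geq0$, $c_1\neq0$ and $\gamma_1>0$.
\end{theorem}

\begin{proof}
Let $b_n$ denote either $n$ or $p_n$, so that $b_N=O(N\log N)$. For an integer $C\geq1$, let $\cA^{C}_N$ consist of those $C$-admissible tuples $(\tilde q(b_n))_{n\leq N}$ in which $\tilde q$ is a sum of at most $C$ real powers whose coefficients and exponents all lie in $N^{-C}\Z\cap[-C,C]$. This is a polynomial family. Almost surely the conclusion of Theorem \ref{T:main} holds for $\cA^C$ for every $C$ and both choices of $(b_n)$.

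Now let $q$ be given, and put $\gamma=\min(\gamma_1,1)$. For large $s$ the derivative $q'(s)$ has constant sign and modulus at least a constant times $s^{\gamma-1}$. So an interval of length $3$ contains $O(b_N^{1-\gamma})$ of the terms $q(b_1),\dots,q(b_N)$, which is at most $N^{1-\gamma/2}$ for large $N$.

Round the coefficients and exponents of $q$ to $N^{-C}\Z$, obtaining $\tilde q$. For $n\leq N$ this changes $q(b_n)$ by $O(N^{-C}b_N^{\gamma_1+1})$. If $C$ is large in terms of $q$, then for all large $N$ the change is at most $1/N$ and $(\tilde q(b_n))_{n\leq N}$ belongs to $\cA_N^C$. For smooth $f$, the averages along $q(b_n)$ and along $\tilde q(b_n)$ differ by $O(1/N)$ uniformly in the starting point. The theorem follows.
\end{proof}

\end{document}
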